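\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Sv}{\vec{S}}
\newcommand{\ev}{\vec{e}_3}
\newcommand{\pt}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Small Half-Wave Maps in Two Dimensions]{Small Half-Wave Maps in Two Dimensions:\\ Global Regularity and Growth of the Critical Norm}
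\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the half-wave maps equation
$$
\pt_t \Sv = \Sv \wedge |\nabla| \Sv
$$
for maps from $\R^2$ to the sphere $\Ss^2$. We prove global regularity for small data in a weighted Sobolev space which have Gevrey regularity, of any order, in the angular variable. Unless constant, these solutions do not scatter to free waves. Their radiation field follows, in logarithmic time, a cubic equation on the Hardy space, which we control through a Lax pair of Hankel type. We also find arbitrarily small radial data whose solutions are unbounded in the critical space $\dot H^1$. Hence the critical small data estimate known in higher dimensions is false in dimension two.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

For the classical Heisenberg ferromagnet and for wave maps, small perturbations of a constant state in two or more space dimensions disperse and stay small in the scale-invariant norm. It is natural to ask whether long-range spin systems of Haldane--Shastry type behave in the same way. Their continuum model, which goes back to \cite{Zh,LS,KS}, is the {\bf half-wave maps equation}
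\be \tag{HWM} \label{hwm}
\pt_t \Sv = \Sv \wedge |\nabla| \Sv, \qquad \Sv : \R \times \R^d \to \Ss^2 .
\ee
It conserves the energy $\frac12 \int \Sv \cdot |\nabla| \Sv\,dx$ and, for maps tending to $\ev=(0,0,1)$ at infinity, the mass $\int (1-S_3)\,dx$. The scaling $\Sv(\lambda t,\lambda x)$ preserves the norm of $\dot H^{d/2}$, so the problem is energy-supercritical when $d \geq 2$.

For $d=1$, G\'erard and Lenzmann \cite{GL1} discovered that the commutator of the spin field with the Hilbert transform, which is built from Hankel operators, is a Lax operator. This led to a global theory for rational data \cite{GL2} and in the energy space \cite{GL3,TT}. In higher dimensions the known results rest on dispersion. Krieger and Sire \cite{KS} proved global regularity for data that are small in $\dot B^{d/2}_{2,1}$ when $d \geq 5$. They pointed out that dimensions $d \leq 3$ are harder, because some cubic terms seem to lack the null structure of wave maps. The case $d=4$ is due to Kiesenhofer and Krieger \cite{KK}; see also Liu \cite{Li}. Marsden \cite{Ma} treated $d=3$ under additional hypotheses of decay and angular regularity. In all these results the critical norm remains small for all times. To our knowledge, no small data global result is available for $d=2$.

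This paper deals with the case $d=2$. Here the null condition does fail, and the cubic terms have a cumulative effect. We control this effect with the Lax operator of \cite{GL1}, applied along each light ray.

We first pass to the stereographic coordinate $z = (S_1-\ii S_2)/(1+S_3)$, as is customary for Schr\"odinger maps. For $w = S_1 - \ii S_2$, equation \eqref{hwm} reads $\ii \pt_t w = S_3 |\nabla| w - w |\nabla| S_3$ and $\pt_t S_3 = \mathrm{Im}(w |\nabla| \bar w)$. Hence it is equivalent to
$$
\ii \pt_t z = \tfrac12 |\nabla| w - z |\nabla| S_3 - \tfrac12 z^2 |\nabla| \bar w .
$$
With $g = \bar z/(1+|z|^2)$ we have $\bar w = 2g$, $S_3 = 1-2zg$ and $w = 2z-2z^2g$. We obtain
\be \label{eq:z}
\ii \pt_t z = |\nabla| z + \Nc[z], \qquad \Nc[z] = \Nc\Big(z,z,\frac{z}{1+|z|^2}\Big),
\ee
where, writing $\delta_y f(x) = f(x+y)-f(x)$,
\be \label{def:N}
\Nc(f_1,f_2,f_3) = -[[|\nabla|,f_1],f_2]\bar f_3 = c_d \int_{\R^d} \frac{\delta_y f_1(x)\, \delta_y f_2(x)\, \bar f_3(x+y)}{|y|^{d+1}}\,dy .
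\ee
Here $c_1 = 1/\pi$ and $c_2 = 1/(2\pi)$. When $d=1$, we write $\Rc$ in place of $\Nc$ and call the variable $q$.

Let $L^2_+$ be the Hardy space of those $F \in L^2(\R)$ whose Fourier transform $\widehat F(\rho)=\int e^{-\ii q\rho}F(q)\,dq$ vanishes for $\rho<0$. Free waves are parametrized by their radiation fields through the unitary maps $U_t = e^{-\ii t|\nabla|}U_0 : L^2(\Ss^1;L^2_+) \to L^2(\R^2)$ given by
\be \label{def:U}
U_t F(x) = \frac{e^{\ii\pi/4}}{(2\pi)^{3/2}} \int_{\Ss^1}\int_0^\infty e^{\ii\rho(x\cdot\omega-t)} \widehat F(\rho,\omega) \rho^{1/2}\,d\rho\,d\omega .
\ee
Near the light cone, $U_tF(r\omega)$ is close to $t^{-1/2}F(r-t,\omega)$. Inserting this into \eqref{eq:z} suggests the {\bf resonant equation}
\be \label{eq:res}
\ii \pt_s F = \Rc(F,F,F), \qquad s = \log t,
\ee
in which $\omega$ is a parameter. Given $a>0$ and $p \geq 1$, we set
$$
\alpha = \min\Big\{\frac a2, \frac{10^{-3}}{p+1}\Big\}, \qquad X = \{F \in L^2_+ : \jb{q}^\alpha F \in H^8\}, \qquad \Xc = H^1(\Ss^1;X).
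$$
We shall see that \eqref{eq:res} has a global flow $\Phi_s$ on $X$ and on $\Xc$. Let $\Omega = \pt_\theta$ denote the angular derivative. Implicit constants may depend on $a$ and $p$.

\begin{theorem}[Global Regularity and Modified Scattering] \label{thm:main}
For every $a>0$ and $p \geq 1$ there is $\eps_0>0$ with the following property. If $\Sv_0 : \R^2 \to \Ss^2$ satisfies
\be \label{hyp}
\eps := \sup_{n \geq 0} \frac{1}{(n!)^{p}} \big\| \jb{x}^a \Omega^n (\Sv_0 - \ev) \big\|_{H^8(\R^2)} \leq \eps_0,
\ee
then \eqref{hwm} has a unique solution $\Sv \in \ev + C(\R;H^8)$ with $\Sv(0)=\Sv_0$. It is smooth if $\Sv_0-\ev \in H^\infty$. Moreover, there is $G \in \Xc$ such that, for $t \geq 1$,
\be \label{eq:scat}
\| U_t^* z(t) - \Phi_{\log t} G \|_{\Xc} \lesssim \eps^3 t^{-\alpha/10}, \qquad \|z(t)\|_{L^\infty} \lesssim \eps\, t^{-\alpha/10} .
\ee
\end{theorem}

The nonlinear correction in \eqref{eq:scat} cannot be dropped.

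\begin{corollary} \label{cor}
If $\Sv_0$ in Theorem \ref{thm:main} is not constant, then $e^{\ii t|\nabla|}z(t)$ has no limit as $t \to \infty$ in any of the spaces $L^2$, $\dot H^{1/2}$, $\dot H^1$.
\end{corollary}

It can even make the critical norm unbounded.

\begin{theorem}[Growth of the Critical Norm] \label{thm:growth}
For every $\eps>0$, equation \eqref{hwm} on $\R^2$ has a radial solution $\Sv \in \ev + C([0,\infty);H^8)$ such that
$$
\|\Sv(0)-\ev\|_{H^8} \leq \eps \quad \mbox{and} \quad \limsup_{t \to \infty} \|\Sv(t)\|_{\dot H^\nu} = \infty \quad \mbox{for all } \tfrac12 < \nu \leq 1 .
$$
\end{theorem}

\begin{remarks*}
1) Hypothesis \eqref{hyp} involves no symmetry. For a suitable $p$, it covers all small multiples $z_0=\eps\phi$ of any compactly supported function $\phi$ of any Gevrey class. For radial or $m$-equivariant data it reduces to smallness of $\jb{x}^a(\Sv_0-\ev)$ in $H^8$. We do not know whether Theorem \ref{thm:main} holds with finitely many angular derivatives.

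2) Approximating the datum of Theorem \ref{thm:growth} in $H^8$ gives smooth data, constant outside a compact set and arbitrarily small in $\dot B^1_{2,1}$, whose solutions become arbitrarily large in $\dot H^1$. Thus the critical bound behind \cite{KS,KK} is false for $d=2$.

3) Equation \eqref{eq:res} is an asymptotic system in the sense of H\"ormander and of Lindblad--Rodnianski \cite{LR}; see \cite{Yu} for local cubic wave equations in the plane. The idea of deriving norm growth from modified scattering is due to Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV}. Xu \cite{Xu} applied it to a wave guide equation whose resonant system is of Szeg\H{o} type. In those works, a conserved norm of the resonant system controls the energy estimates. Our nonlinearity contains a derivative, and we have no such norm. Instead we prove directly that $\Phi_s$ and its linearization grow at most like $e^{C\eps^2 s}=t^{C\eps^2}$. This is beaten by the error terms, which decay like a fixed power of $t$. They also lose angular derivatives, which we recover from a shrinking Gevrey radius as in the abstract Cauchy--Kovalevskaya theorem \cite{Ni}.

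4) Identity \eqref{eq:W} below is modeled on the explicit formulas of \cite{Ge,GL2}, and \eqref{eq:stable} is a quantitative form of the strong stability studied in \cite{GL3}. Baire's theorem and colliding singular values were used to produce turbulent solutions of the Szeg\H{o} equation in \cite{GG,GP}.
\end{remarks*}

\section{A Lax Pair for the Resonant Equation}

\subsection{Trilinear Estimates}

Let $\Nc^L$ be given by \eqref{def:N} with the integral restricted to $|y| \leq L$, and let $E^L$ be the $L$-neighborhood of a set $E$.

\begin{lemma} \label{lem:tri}
Let $d \in \{1,2\}$, $L>0$, $\{i,j,k\}=\{1,2,3\}$ and $f=(f_1,f_2,f_3)$. Let $b_l \geq 0$ with $b=b_1+b_2+b_3 \leq \frac12$. Then
\begin{align}
\|(\Nc-\Nc^L)(f)\|_{L^2} &\lesssim L^{-1} \|f_i\|_{L^2}\|f_j\|_{L^\infty}\|f_k\|_{L^\infty}, \label{tri1}\\
\|\Nc^L(f)\|_{L^2(E)} &\lesssim \|f_i\|_{L^2(E^L)}\|f_j\|_{W^{2,\infty}(E^L)}\|f_k\|_{W^{2,\infty}(E^L)}, \label{tri2}\\
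\|\jb{x}^b\Nc(f)\|_{L^2} &\lesssim \|\jb{x}^{b_i}f_i\|_{L^2}\|\jb{x}^{b_j}f_j\|_{W^{2,\infty}}\|\jb{x}^{b_k}f_k\|_{W^{2,\infty}}. \label{tri3}
\end{align}
\end{lemma}

\begin{proof}
Minkowski's inequality gives \eqref{tri1} and reduces \eqref{tri2} to $L \leq 1$. If $i=3$, the two differences contribute $O(|y|^2)$ and the kernel is integrable. If $i=1$, we write
$$
\delta_yf_2(x)\bar f_3(x+y) = y\cdot\nabla f_2(x)\bar f_3(x)+O(|y|^2)
$$
and use the uniform $L^2$ bound for truncated Riesz transforms. The case $i=2$ is symmetric. For \eqref{tri3}, we apply \eqref{tri2} to $\Nc^1$ on unit cubes, and we use $\jb{x} \leq 2\jb{x+y}\jb{y}$ when $|y|>1$.
\end{proof}

When eight derivatives fall on $\Nc(f)$, two of the factors receive at most four. So Lemma \ref{lem:tri} also holds with $H^8$ and $W^{6,\infty}$ norms, after summing over $i$. In particular, \eqref{eq:z} is locally well-posed in $H^8(\R^2)$, with solutions that are Lipschitz in $L^2$ as long as they stay bounded in $H^8$. Likewise $\|\Nc[z]\|_{H^k} \leq C(\|z\|_{H^{k-1}})\|z\|_{H^k}$ for $k \geq 9$, so that higher regularity persists.

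\subsection{The Lax Equation}

We write elements of $L^2_+$ as $F(q)=\int_0^\infty e^{\ii q\rho}u(\rho)\,d\rho$. For inputs of frequencies $\rho_1,\rho_2,\rho_3>0$, the operator $\Rc$ has output frequency $\rho=\rho_1+\rho_2-\rho_3$ and symbol
$$
-|\rho|+|\rho_1-\rho_3|+|\rho_2-\rho_3|-\rho_3 .
$$
This equals $-2\min(\rho,\rho_1,\rho_2,\rho_3)$ if $\rho>0$, and it vanishes otherwise. Hence $\Rc$ preserves the Hardy space, and \eqref{eq:res} is an ordinary differential equation on $X$ and on $\Xc$. It takes the form $\pt_s u = 2\ii\,\Cc(u,u,u)$ with
$$
\Cc(u_1,u_2,u_3)(\rho) = \iint \min(\rho,\rho_1,\rho_2,\rho_3)\, u_1(\rho_1)u_2(\rho_2)\bar u_3(\rho_3)\,d\rho_1d\rho_2 .
$$
The same coupling, with a different symplectic form, defines the conformal flow of \cite{Bi}.

In this section, $\|\cdot\|$ is the norm of $L^2(\R_+)$ or the operator norm, and $\|u\|_k=\|\jb{\rho}^ku\|$. The shifts $\tau_c\phi=\phi(\cdot+c)$ form a contraction semigroup on $L^2(\R_+)$, whose generator is the derivative $\pt$ with domain $H^1(\R_+)$. Let $\Gamma$ be the Hankel operator with kernel $u(\xi+\xi')$. Up to a constant and a reflection, it is the Fourier representation of the commutator of $F$ with the Hilbert transform. We define
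$$
K=\Gamma\Gamma^*=\int_0^\infty \langle\,\cdot\,,\tau_cu\rangle\,\tau_cu\,dc \qquad \mbox{and} \qquad B\phi=2\ii\,\Cc(\phi,u,u).
$$
Then $\mathrm{Tr}\,K=\int\rho|u|^2d\rho$. If $\|u\|_8<\infty$, the operator $B$ is bounded and skew-adjoint.

\begin{proposition}[Lax Pair] \label{prop:lax}
Let $u(s)$ be a local solution with $\|u_0\|_8<\infty$. Then
$$
\frac{d}{ds}K=[B,K].
$$
Let $W=W(s)$ be the unitary solution of $\pt_sW=BW$ with $W(0)=\mathrm{Id}$, and let $\Ac=\pt+2\ii sK_0$. Then $W$ preserves $H^1(\R_+)$ and the trace at $0$, and
\be \label{eq:W}
u(s)=Wu_0, \qquad K(s)=WK_0W^*, \qquad \pt W=W\Ac, \qquad \tau_\rho W=We^{\rho\Ac}.
\ee
\end{proposition}

\begin{proof}
The minimum in $\Cc$ is the length of the interval $\max(0,\rho-\rho_2) \leq c \leq \min(\rho,\rho_1)$. Therefore
\be \label{eq:B}
B\phi(\rho)=2\ii\int_0^\rho (K\tau_c\phi)(\rho-c)\,dc .
\ee
The kernel $\Xi(\xi,c)=(K\tau_cu)(\xi)$ of $\Gamma\Gamma^*\Gamma$ is symmetric. By \eqref{eq:B} and $\pt_su=Bu$, the kernel of $\pt_s\Gamma$ is
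$$
2\ii\int_0^{\xi+\xi'}\Xi(\xi+\xi'-c,c)\,dc .
$$
The part $c>\xi'$ equals $(B\tau_{\xi'}u)(\xi)$, which is the kernel of $B\Gamma$. By the symmetry of $\Xi$, the part $c<\xi'$ is the transposed kernel. Thus $\pt_s\Gamma=B\Gamma+\Gamma B^T$. Since $B^T$ is skew-adjoint, we obtain the Lax equation and the first two identities in \eqref{eq:W}.

Next, \eqref{eq:B} gives $[\tau_b,B]=2\ii\int_0^b\tau_{b-c}K\tau_c\,dc$. Hence $B$ is bounded on $H^1(\R_+)$ and $[\pt,B]=2\ii K$. Moreover $B\phi(0)=0$. So $W$ and $W^*$ preserve $H^1(\R_+)$ and the trace, and $\pt_s(W^*\pt W)=2\ii W^*KW=2\ii K_0$. This gives the remaining identities.
\end{proof}

\subsection{Exponential Bounds}

The conserved trace of $K$ limits how fast $K$ can move mass across dyadic scales.

\begin{lemma} \label{lem:chi}
Let $\mathrm{Tr}\,K \leq 1$ and let $J \geq 1$ be an integer. Then there is a Lipschitz function $\chi:\R_+\to[0,1]$, equal to $0$ on $[0,2^J]$ and to $1$ on $[2^{3J},\infty)$, with $\|\chi'\|_{L^\infty}+\|[\chi,K]\| \lesssim J^{-2}$.
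\end{lemma}

\begin{proof}
For $j\in\mathbb Z$, let $P_j$ be the restriction to $[2^j,2^{j+1})$, and put
$$
b_j^2=\int_{2^j}^{2^{j+2}}\rho|u|^2d\rho, \qquad c_j=\sum_l2^{-|j-l|/8}b_l .
$$
Then $\sum c_j^2\lesssim1$ and $c_l\leq2^{|j-l|/8}c_j$. The Hilbert--Schmidt norm gives
$$
\|P_j\Gamma P_l\| \leq 2^{-|j-l|/2}b_{\max(j,l)} \leq 2^{-3|j-l|/8}c_j ,
$$
and hence $\|P_jKP_l\|\lesssim2^{-|j-l|/4}c_jc_l$.

Let $\chi_i$ rise linearly from $0$ to $1$ on $[2^i,2^{i+1}]$ and be constant on either side. The block $P_j[\chi_i,K]P_l$ vanishes unless $\min(j,l)\leq i\leq\max(j,l)$, in which case its norm is $O(2^{-|j-l|/8}c_i^2)$. Among the indices $J\leq i<3J$ we can choose $J$ with $c_i^2\lesssim1/J$. Let $\chi$ be the average of the corresponding $\chi_i$. Then $|\chi'|\leq 2^{-J}$ and
$$
\|P_j[\chi,K]P_l\|\lesssim(1+|j-l|)\,2^{-|j-l|/8}J^{-2} .
$$
Schur's test concludes the proof.
\end{proof}

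\begin{proposition} \label{prop:flow}
The flow $\Phi_s$ is global on $X$. Let $\|G\|_X\leq\eps$, and let $M(s,s')$ be the propagator of the linearization of \eqref{eq:res} along $\Phi_sG$. Then, for $s,s'\in[0,s_*]$,
$$
\|\Phi_sG\|_X\leq C\eps\, e^{C\eps^2s_*}, \qquad \|M(s,s')\|_{X\to X}\leq Ce^{C\eps^2s_*}.
$$
The same statements hold with $\Xc$ in place of $X$.
\end{proposition}

\begin{proof}
Negative times are covered by the symmetry $u(s)\mapsto\bar u(-s)$. Since $\Phi_s(\eps G)=\eps\Phi_{\eps^2s}G$, we may take $\eps$ to be a fixed small constant, so that $\|u_0\|_8\leq1$. We call a quantity {\em tame} if it is bounded by $Ce^{Cs_*}$. Let $s\leq s_*$ be a time of existence.

{\em Step 1: low frequencies.} Let $\eta=2^{-20}$ and $N=C_0(1+s)$, with $C_0$ chosen in Step 2. We claim that there is a tame $\rho_0\geq1$ such that
\be \label{eq:stable}
\|e^{\rho_0\Ac}\phi\|\leq\eta\|\phi\| \quad \mbox{whenever } \mathrm{supp}\,\phi\subset[0,N].
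\ee
We may assume $\phi\in H^1(\R_+)$. By \eqref{eq:W}, the function $\psi(c)=W\tau_c\phi$ solves $\pt_c\psi=(\pt-2\ii sK(s))\psi$, with $\psi(N)=0$ and $\|\psi(c)\|\leq\|\phi\|$. By the Lax equation, Lemma \ref{lem:chi} applies to $K(s)$. With the resulting $\chi$, we have
$$
\pt_c\langle\chi\psi,\psi\rangle=-\langle\chi'\psi,\psi\rangle-2\ii s\langle[\chi,K(s)]\psi,\psi\rangle .
$$
We integrate over $[0,N]$ and put $\rho_0=2^{3J}$ to find
$$
\|e^{\rho_0\Ac}\phi\|^2=\|\tau_{\rho_0}W\phi\|^2\leq\langle\chi W\phi,W\phi\rangle\lesssim N(1+s)J^{-2}\|\phi\|^2 .
$$
Taking $J$ comparable to a large multiple of $1+s$ proves the claim.

{\em Step 2: the $H^8$ norm.} We iterate \eqref{eq:stable}, in the spirit of Morawetz \cite{Mo}. Put
$$
n(\rho)=\|\tau_\rho u(s)\|=\|e^{\rho\Ac}u_0\|, \qquad n_0(\rho)=\|\tau_\rho u_0\|\leq\jb{\rho}^{-8}, \qquad k(\rho)=2s\|\tau_{N+\rho}K_0\| .
$$
The integral formula for $K_0$ gives $k(\rho)\lesssim s\,n_0(N+\rho)$. We fix $C_0$ so that $\|k\|_{L^1}\leq\eta$. Split $e^{\rho\Ac}u_0$ at frequency $N$. To the low part we apply \eqref{eq:stable}. We bound the high part by means of the formula $e^{\rho\Ac}u_0=\tau_\rho u_0+2\ii s\int_0^\rho\tau_{\rho-c}K_0e^{c\Ac}u_0\,dc$. As $e^{\rho_0\Ac}$ is a contraction, this yields
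$$
n(\rho+\rho_0)\leq\eta\,n(\rho)+n_0(\rho)+(k*n)(\rho).
$$
Since $n\leq1$, integration gives $\|n\|_{L^1}\lesssim\rho_0$.

Now let $\mathsf w(\rho)=(1+\rho/\rho_0)^{15/2}$. Then $\mathsf w(\rho+\rho_0)\leq2^8\mathsf w(\rho)$ and $\mathsf w(\rho+\rho')\leq2^8(\mathsf w(\rho)+\mathsf w(\rho'))$. Therefore
$$
\|\mathsf wn\|\leq(2^8+2^{16})\eta\|\mathsf wn\|+C\big(\rho_0^{1/2}+\|\mathsf wn_0\|+\|\mathsf wk\|\,\|n\|_{L^1}\big).
$$
All these norms are finite, because $\|u\|_8^2\sim\|u\|^2+\int\rho^{15}n^2d\rho$. We conclude that $\|\mathsf wn\|\lesssim(1+s)\rho_0$. Thus $\|u(s)\|_8$ is tame.

{\em Step 3: the weight.} By \eqref{eq:W}, the norm of $W$ on $H^1(\R_+)$ is $O(1+s)$. By interpolation, the same is true on $H^\alpha(\R_+)$. Since $\alpha<\frac12$, extension by zero is bounded from $H^\alpha(\R_+)$ to $H^\alpha(\R)$; see \cite[Chapter 1]{LM}. Hence $\|\jb{q}^\alpha F\|_{L^2}\lesssim1+s$ for $F=\Phi_sG$. By \eqref{tri3} and interpolation,
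$$
\pt_s\|F\|_X\lesssim\|\jb{q}^{7\alpha/8}F\|_{H^8}\|\jb{q}^{\alpha/8}F\|_{H^7}\|F\|_{H^8}\lesssim\|F\|_X^{7/8}\|\jb{q}^\alpha F\|_{L^2}^{1/8}\|F\|_{H^8}^2 .
$$
This inequality is sublinear in $\|F\|_X$. So $\|F\|_X$ is tame, and the flow is global.

{\em Step 4: the linearization in $L^2$.} Let tildes refer to a second, nearby solution. For $\phi\in H^1(\R_+)$, the function $\psi(c)=\tilde We^{c\Ac}\phi$ solves
$$
\pt_c\psi=\pt\psi-2\ii s\tilde W(\tilde K_0-K_0)e^{c\Ac}\phi, \qquad \psi(0)=\tilde W\phi .
$$
Its trace at $0$ is $(We^{c\Ac}\phi)(0)=(W\phi)(c)$. Integrating along characteristics, we get
$$
\|\tilde W\phi-W\phi\|_{L^2(0,R)}\leq2s\|\tilde K_0-K_0\|\int_0^R\|e^{c\Ac}\phi\|\,dc
$$
for every $R$, and by density this holds for $\phi=u_0$. Also $\|\tilde K_0-K_0\|\lesssim\|\tilde u_0-u_0\|$, by the integral formula for $K$. Thus $\|\tilde u(s)-u(s)\|\lesssim(1+s\rho_0)\|\tilde u_0-u_0\|$, and $M(s,0)$ has tame norm on $L^2$.

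The linearized equation reads $\pt_sv=2\ii\,(2\,\Cc(v,u,u)+\Cc(u,u,v))$. The operator in parentheses is bounded and symmetric for $\mathrm{Re}\langle\cdot,\cdot\rangle$. So $M(s,0)$ preserves $\mathrm{Im}\langle\cdot,\cdot\rangle$, and its inverse has the same norm. Hence $M(s,s')$ has tame norm on $L^2$.

{\em Step 5: the linearization in $X$ and $\Xc$.} For the term $\Cc(v,u,u)$ we use its self-adjointness and
$$
|\jb{\rho}^8-\jb{\rho_1}^8|\lesssim\jb{\rho_1}^7|\rho_2-\rho_3|+|\rho_2-\rho_3|^8 .
$$
For $\Cc(u,u,v)$ we use $\rho\leq\rho_1+\rho_2$. In Young's inequality, we bound the minimum by the frequency of a factor placed in $L^1$. This gives
$$
|\pt_s\|v\|_8|\lesssim\|u\|_8^2\|v\|_7\leq\|u\|_8^2\|v\|_8^{7/8}\|v\|^{1/8} .
$$
So $M(s,s')$ has tame norm on $H^8$. By \eqref{tri3}, the linearized vector field maps $H^8\cap L^2_+$ to $X$ with norm $O(\|F\|_X^2)$. Integration in $s$ gives the bound on $X$.

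Finally, $\Xc\subset L^\infty(\Ss^1;X)$, so the bounds above hold uniformly in the angle. We have $\Omega F=M(s,0)\Omega G$. Moreover, $\Omega v$ solves the linearized equation with a source of size $\|F\|_X\|\Omega F\|_X\|v\|_X$. Duhamel's formula gives the bounds on $\Xc$.
\end{proof}

\subsection{Unbounded Orbits}

\begin{proposition} \label{prop:baire}
There are arbitrarily small $G\in X$ with $\sup_{s\geq0}\|\Phi_sG\|_{\dot H^\nu}=\infty$ for all $\nu\in(\frac12,1]$.
\end{proposition}

\begin{proof}
Let $X_0$ be the closure in $X$ of the data $u_0=\sum_jc_je^{-\beta_j\rho}$, where the sum is finite, the $c_j$ are real and nonzero, and the $\beta_j>0$ are distinct. We show that, for each $\nu$ and $R$, the open set $\{G\in X_0:\sup_{s\geq0}\|\Phi_sG\|_{\dot H^\nu}>R\}$ is dense. Baire's theorem and conservation of the $L^2$ norm then give the result.

Given such a sum $u_0$, choose two new exponents $\beta_\pm$ and a small $\eta>0$. Consider the data
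$$
u_0+\eta\big((1-\vartheta)e^{-\beta_+\rho}-\vartheta e^{-\beta_-\rho}\big), \qquad 0\leq\vartheta\leq1 .
$$
The span $V$ of all the exponentials involved is invariant under $\pt$ and under the real symmetric operator $\Gamma$. On $V$, this operator has exactly two eigenvalues $\lambda_+(\vartheta)\geq\lambda_-(\vartheta)$ near zero. By Sylvester's law of inertia, $\lambda_+>0>\lambda_-$, except that $\lambda_-(0)=0$ and $\lambda_+(1)=0$. Hence $\lambda_++\lambda_-$ has a first zero $\vartheta_*\in(0,1)$.

For $0<\vartheta<\vartheta_*$, the numbers $\lambda_\pm^2$ are simple eigenvalues of $K_0=\Gamma^2$ on $V$. Let $e_\pm$ be real unit eigenvectors. Differentiating $\lambda_+e_+=\Gamma e_+$ gives $\lambda_+e_+'=-e_+(0)u-\Gamma e_+'$, where $u$ is the datum. Therefore
$$
(\lambda_++\lambda_-)\langle e_+',e_-\rangle=-\lambda_-e_+(0)e_-(0).
$$
Thus $\min|e_\pm(0)|\to0$ as $\vartheta\uparrow\vartheta_*$, while $\lambda_\pm$ stay away from zero.

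Fix $\vartheta$ and one such pair $(\lambda,e)$. By first-order perturbation theory, $\Ac|_V$ has an eigenvalue $2\ii s\lambda^2-\frac12e(0)^2+O(1/s)$ with eigenvector $e+O(1/s)$ as $s\to\infty$. So $\|\tau_\rho We\|=\|e^{\rho\Ac}e\|\to\exp(-\rho\, e(0)^2/2)$. On the other hand, $We$ is a unit eigenvector of $\Gamma(s)\Gamma(s)^*$. The Hilbert--Schmidt norm then gives
$$
|\lambda|\,\|\tau_\rho We\|\leq\|\tau_\rho\Gamma(s)\|\lesssim\rho^{1/2-\nu}\|\Phi_sG\|_{\dot H^\nu}.
$$
We take $\rho$ large and then $\vartheta$ close to $\vartheta_*$ to obtain $\sup_s\|\Phi_sG\|_{\dot H^\nu}>R$.
\end{proof}

\section{Link to Half-Wave Maps in the Plane}

Throughout this section, $T\geq1$ and
$$
h=T^{-3\alpha/2}, \qquad I=[T,e^hT], \qquad \ell=\log(2T), \qquad D=\{|x|<T/2\}.
$$
We also use the interior norm $\|z\|_\inn=\|z\|_{L^\infty_IH^8(D)}+\|z\|_{L^2_IW^{6,\infty}(D)}$.

\subsection{Angular Modes and Free Waves}

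A function $f(x)$ or $F(q,\omega)$ is a {\em pure mode} of order $m$ if $\Omega f=\ii mf$. The maps $U_t$ commute with $\Omega$. The derivatives $\pt_\pm=\pt_1\pm\ii\pt_2$ send pure modes to pure modes, and $\pt_\pm U_t=U_te^{\pm\ii\theta}\pt_q$.

For a rotation invariant norm $Y$ and $f=\sum f_m$ expanded in pure modes, we put
$$
\|f\|_{[Y]}^2=\sum_m\jb{m}^2\|f_m\|_Y^2, \qquad \|f\|_{Y,\sigma}=\sum_{n\geq0}\frac{\sigma^n}{(n!)^{p+1}}\|\Omega^nf\|_{[Y]} \qquad (0<\sigma\leq1).
$$
We norm $\Xc$ by $[X]$, and we write $\|F\|_\sigma=\|F\|_{X,\sigma}$ and $|F|_\sigma=\|F\|_\sigma-\|F\|_\Xc$. The sequences with $\sum\jb{m}^2|c_m|^2<\infty$ form a convolution algebra, and $\Omega$ obeys Leibniz' rule. Hence {\em any bound on pure modes for a multilinear map commuting with rotations extends to the norms $\|\cdot\|_{Y,\sigma}$, uniformly in $\sigma$.}

\begin{lemma} \label{lem:lin}
Let $f$ and $F$ be pure modes of order $m$. Then, uniformly in $m$,
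\begin{gather}
\|\jb{x}^{1/2}f\|_{W^{6,\infty}}\lesssim\|f\|_{H^8}, \label{lin1}\\
\|e^{-\ii t|\nabla|}f\|_\inn\lesssim\ell\|f\|_{H^8}, \qquad \|U_tF\|_\inn\lesssim\ell\, T^{-\alpha}\|F\|_X, \label{lin2}\\
U_tF(r\omega)=r^{-1/2}\big(F(r-t,\omega)+\ii F(-r-t,-\omega)\big)+O\big(\jb{m}^4r^{-1}\|F\|_{L^2}\big), \label{lin3}\\
\|U_t^*f\|_{H^8(|q|>\Lambda)}\lesssim\Lambda^{-b}\|\jb{x}^bf\|_{H^8} \quad \mbox{for } 0<b\leq\tfrac12,\ \Lambda\geq\max(1,2|t|). \label{lin4}
\end{gather}
\end{lemma}

\begin{proof}
Since $|f|$ is radial, we have $\|f\|^2_{L^\infty(R/2<|x|<R)}\lesssim R^{-1}\|f\|^2_{H^1(|x|<R)}$ for $R\geq1$. Together with Sobolev's inequality in the unit disc and the use of $\pt_\pm$, this gives \eqref{lin1}. We also have the local energy estimate
$$
\int_\R\|e^{-\ii t|\nabla|}f\|^2_{L^2(|x|<R)}dt\lesssim R\|f\|^2_{L^2} .
$$
It follows by cutting $\widehat f$ into four sectors and using Plancherel's theorem in $t$ and in one space variable. Combining the two bounds and summing over $O(\ell)$ dyadic radii, as in \cite{KSS}, gives the first part of \eqref{lin2}.

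Formula \eqref{def:U} defines a contraction on all of $L^2(\R\times\Ss^1)$, with kernel $c\,(x\cdot\omega-t-q+\ii0)^{-3/2}$. Split $F$ smoothly into a part supported in $|q|\leq T/4$ and a part supported in $|q|\geq T/8$. Normalize $\|F\|_X=1$. The second part is $O(T^{-\alpha})$ in $H^8$, and the previous bound applies to it. The first part is $O(T^{1/2-\alpha})$ in $L^1$. By the form of the kernel, its contribution is $O(T^{-1-\alpha})$ on $I\times D$, together with its derivatives. This proves \eqref{lin2}.

For \eqref{lin4}, we use $\pt_\pm$ to reduce to $L^2$ norms, and we split $f$ at $|x|=\Lambda/4$. The outer part has norm $O(\Lambda^{-b}\|\jb{x}^bf\|_{L^2})$. The inner part contributes $O(|q|^{-3/2}\Lambda^{1-b}\|\jb{x}^bf\|_{L^2})$ for $|q|>\Lambda$.

Finally, stationary phase \cite[Theorem 7.7.5]{Ho} gives, for $\lambda>0$,
$$
\int_{\Ss^1}e^{\ii\lambda\omega\cdot\omega'}\phi(\omega')\,d\omega'=\sqrt{\frac{2\pi}{\lambda}}\,\Big(\sum_\pm e^{\pm\ii(\lambda-\pi/4)}\phi(\pm\omega)+O\big(\jb{\lambda}^{-1}\|\phi\|_{C^4}\big)\Big).
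$$
We take $\lambda=r\rho$ and apply the Cauchy--Schwarz inequality in $\rho$ to obtain \eqref{lin3}.
\end{proof}

\subsection{The Cubic Term}

In the next estimate, the first error term loses no angular derivatives, and the gain in the second is independent of $\alpha$. We shall need both facts.

\begin{lemma} \label{lem:cubic}
Let $F_1,F_2,F_3$ be pure modes of orders $m_1,m_2,m_3$ with $\|F_l\|_X\leq1$, and let $\mu=\jb{m_1}\jb{m_2}\jb{m_3}$. Then
$$
\int_I\big\|\Nc(U_tF_1,U_tF_2,U_tF_3)-t^{-1}U_t\Rc(F_1,F_2,F_3)\big\|_{H^8}\,dt\lesssim\ell^3h^2+\mu^4T^{-1/16}.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tri} we may assume that $T$ is large. The operators $\pt_\pm$ and $e^{\pm\ii\theta}\pt_q$ obey the same Leibniz rule on $\Nc$ and on $\Rc$. So it suffices to prove the bound in $L^2$, where one input carries up to eight derivatives and the other two carry up to four. We rename the differentiated inputs $F_i$ and $F_j,F_k$. Put $z_l=U_tF_l$ and $R=\Rc(F_1,F_2,F_3)$, and let
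$$
Q=T^{3/4}, \qquad E_n=\{x:||x|-t|\leq nQ\}.
$$
Note that $Q^{-2\alpha}=h$. By \eqref{lin1} and \eqref{lin2}, the waves $z_j,z_k$ are bounded in $L^2_IL^\infty$. So \eqref{tri1} allows us to replace $\Nc$ by $\Nc^Q$ at the cost $O(Q^{-1})$.

{\em Step 1: away from the cone.} By \eqref{tri2} and \eqref{lin2}, the region $|x|\leq T/4$ contributes $O(\ell^3T^{-3\alpha})=O(\ell^3h^2)$ to the $L^1_IL^2$ norm of $\Nc^Q(z_1,z_2,z_3)$. On $\{|x|>T/8\}\setminus E_1$, formula \eqref{lin3} shows that $z_j$ is $O(T^{-1/2}Q^{-\alpha}+\jb{m_j}^4T^{-1})$ in $W^{2,\infty}$, and similarly for $z_k$. Since $|I|\lesssim hT$, the region $\{|x|>T/4\}\setminus E_2$ contributes $O(h^2+\mu^4T^{-1/2})$.

{\em Step 2: removing the incoming waves.} On $E_3$ we put $\tilde z_l(r\omega)=t^{-1/2}F_l(r-t,\omega)$, and we define $\tilde R$ from $R$ in the same way. With $J_t=\{q:|q+2t|\leq3Q\}$, let
$$
\gamma(t)=(Q/T)^{1/2}+\|R\|_{L^2(J_t)}+\|F_i\|_{L^2(J_t)}+\|F_j\|_{H^3(J_t)}+\|F_k\|_{H^3(J_t)}.
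$$
Then $\gamma\lesssim1$, and $\int_I\gamma^2dt\lesssim Q$ by Fubini's theorem. Hence
\be \label{eq:gamma}
\frac1T\int_I(\gamma+\gamma^{1/2})\,dt\lesssim T^{-1/16}.
\ee
We apply \eqref{lin3} to the inputs and their derivatives, and use $r/t=1+O(Q/T)$ and $\pt_\pm=e^{\pm\ii\theta}(\pt_r\pm\ii r^{-1}\pt_\theta)$. This gives
$$
\|z_i-\tilde z_i\|_{L^2(E_3)}\lesssim\jb{m_i}^4\gamma, \qquad \|z_l-\tilde z_l\|_{W^{2,\infty}(E_3)}\lesssim\jb{m_l}^4T^{-1/2}\gamma \quad (l=j,k),
$$
as well as $\|U_tR-\tilde R\|_{L^2(E_2)}\lesssim\mu^4\gamma$. For $l=j,k$, both $z_l$ and $\tilde z_l$ are $O(\jb{m_l}^2T^{-1/2})$ in $W^{2,\infty}(E_3)$. By \eqref{tri2} and \eqref{eq:gamma}, we may therefore replace $z_l$ by $\tilde z_l$ and $U_tR$ by $\tilde R$ when estimating on $E_2$.

Outside $E_2$, the unitarity of $U_t$ gives
$$
\|U_tR\|^2_{L^2(E_2^c)}=\|R\|^2_{L^2}-\|U_tR\|^2_{L^2(E_2)}\leq\|R\|^2_{L^2(|q|>2Q)}+C\mu^4\gamma .
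$$
By \eqref{tri3}, we have $\|R\|_{L^2(|q|>2Q)}\lesssim Q^{-3\alpha}\leq h$. So $t^{-1}U_tR$ contributes $O(h^2+\mu^2T^{-1/16})$ outside $E_2$.

{\em Step 3: integrating out the angle.} It remains to show that
\be \label{eq:polar}
\|\Nc^Q(\tilde z_1,\tilde z_2,\tilde z_3)-t^{-1}\tilde R\|_{L^2(E_2)}\lesssim\mu^2T^{-5/4}.
\ee
By density we may assume that $F_i$ is smooth. Write $x=re^{\ii\theta}$ and $x+y=r'e^{\ii(\theta+\phi)}$. As in \eqref{tri1}, we may enlarge the disc $|y|\leq Q$ to the annulus $|r'-r|\leq Q$, at the cost $O(Q^{-1}T^{-1})$. Let $f_l$ and $f_l'$ be the values of $e^{-\ii m_l\theta}F_l$ at $r-t$ and at $r'-t$. The integral is then $t^{-3/2}e^{\ii(m_1+m_2-m_3)\theta}$ times
$$
\int_{|r'-r|\leq Q}\int_{-\pi}^\pi\frac{(f_1'e^{\ii m_1\phi}-f_1)(f_2'e^{\ii m_2\phi}-f_2)\bar f_3'e^{-\ii m_3\phi}}{\big((r-r')^2+4rr'\sin^2(\phi/2)\big)^{3/2}}\,\frac{r'\,d\phi\,dr'}{2\pi}.
$$
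To prove \eqref{eq:polar}, we must evaluate this up to $O(\mu^2T^{-1/4})$ in $L^2(dr)$.

Only the part of the numerator that is even in $\phi$ contributes. It equals
$$
(f_1'-f_1)(f_2'-f_2)\bar f_3'+O\big(\mu^2\phi^2(|f_1|+|f_1'|)(|f_2|+|f_2'|)|f_3'|\big).
$$
The denominator is comparable to $(|r-r'|+T|\phi|)^3$. By Young's inequality, the remainder therefore contributes $O(\mu^2/T)$. In the main term we write $1=\cos(\phi/2)+O(|\phi|)$ and substitute $v=2\sqrt{rr'}\sin(\phi/2)$. We find
$$
\frac{r'}{2\pi}\int_{-\pi}^\pi\frac{d\phi}{\big((r-r')^2+4rr'\sin^2(\phi/2)\big)^{3/2}}=\frac{1}{\pi(r-r')^2}+O\Big(\frac{1}{T|r-r'|}\Big).
$$
One of $F_1,F_2$ has bounded Lipschitz norm, so the last error contributes $O(Q/T)$. What is left is $\Rc^Q(F_1,F_2,F_3)$, which is $R+O(Q^{-1})$ by \eqref{tri1}. This proves \eqref{eq:polar}.
\end{proof}

\subsection{One Time Step}

Let $\kappa=\alpha/10$, $\sigma=T^{-\kappa}$ and $\sigma'=e^{-\kappa h}\sigma$.

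\begin{proposition} \label{prop:step}
There is $c_0>0$ such that the following holds. Let $t_*\in I$ and $\delta=\|F\|_\sigma\leq c_0T^{\alpha/20}$. Then the solution of \eqref{eq:z} with $z(t_*)=U_{t_*}F$ exists on $I$, and for $t\in I$ we have
$$
\|U_t^*z(t)-\Phi_{\log(t/t_*)}F\|_{\sigma'}\lesssim h\,T^{-\alpha/4}\delta^3, \qquad \|z(t)\|_{L^\infty}\lesssim h^{1/2}\delta .
$$
\end{proposition}

\begin{proof}
We use the two norms
$$
\|z\|_Y=\|z\|_{L^\infty_IH^8}+h^{-1/2}\|z\|_\inn, \qquad \|z\|_{Y'}=\|z\|_{L^\infty_IH^8}+\|z\|_\inn .
$$
For pure modes and any $\{i,j,k\}=\{1,2,3\}$, we claim that
\begin{gather}
\|z\|_{L^\infty_IW^{6,\infty}}\lesssim h^{1/2}\|z\|_Y, \qquad \|z_1z_2\|_Y\lesssim h^{1/2}\|z_1\|_Y\|z_2\|_Y, \label{Y1}\\
\|\Nc(z_1,z_2,z_3)\|_{L^1_IH^8}\lesssim h\|z_i\|_{Y'}\|z_j\|_Y\|z_k\|_Y, \label{Y2}\\
\|\jb{x}^{1/2}\Nc(z_1,z_2,z_3)\|_{L^1_IH^8}\lesssim T^{1/2}\|z_1\|_Y\|z_2\|_Y\|z_3\|_Y. \label{Y3}
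\end{gather}
The first bound in \eqref{Y1} is Sobolev's inequality in $D$ combined with \eqref{lin1} outside $D$. The second then follows from Leibniz' rule. For \eqref{Y2}, we use Lemma \ref{lem:tri} with $L=T/8$. The contribution of $\Nc^L$ on $|x|\leq T/4$ is $O(\prod\|z_l\|_\inn)$. By \eqref{lin1}, all the rest is $O(|I|T^{-1}\prod\|z_l\|_{L^\infty_IH^8})$. For \eqref{Y3}, we use \eqref{tri3}. One $W^{6,\infty}$ factor absorbs the weight by \eqref{lin1}, and the other is placed in $L^2_IW^{6,\infty}$.

All these estimates extend to the Gevrey norms. By \eqref{lin2}, the free wave $z^0=U_tF$ satisfies $\|z^0\|_{Y,\sigma}\lesssim\delta$. By \eqref{lin2} and Minkowski's inequality, the Duhamel operator maps $L^1_IH^8$ to $Y'$ with norm $O(\ell)$, and to $Y$ with norm $O(\ell h^{-1/2})$. We expand $z/(1+|z|^2)$ in a power series using \eqref{Y1}. Since $\ell h^{1/2}\delta^2\lesssim c_0^2$, the contraction principle yields a solution with
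$$
\|z\|_{Y,\sigma}\lesssim\delta, \qquad \|z-z^0\|_{Y',\sigma}\lesssim\ell h\delta^3, \qquad \|\Nc[z]-\Nc(z^0,z^0,z^0)\|_{L^1_IH^8,\sigma}\lesssim\ell h^2\delta^5 .
$$
The $L^\infty$ bound follows from \eqref{Y1}.

The loss of angular derivatives in Lemma \ref{lem:cubic} is paid for by
$$
\|\jb{\Omega}^4F\|_{\sigma'}\lesssim\sigma^{-4}\sup_{n\geq0}\big((n+4)^{4(p+1)}e^{-\kappa hn}\big)\,\delta\lesssim\sigma^{-4}h^{-4(p+1)}\delta .
$$
By the choice of $\alpha$, the cube of $\sigma^{-4}h^{-4(p+1)}$ is at most $T^{1/50}$, and $T^{1/50-1/16}\leq h^2$. With $R=\Rc(F,F,F)$, we conclude that
\be \label{eq:unw}
\|\Nc[z]-t^{-1}U_tR\|_{L^1_IH^8,\sigma'}\lesssim\ell^3h^2(\delta^3+\delta^5).
\ee
Now consider
$$
U_t^*z(t)-F+\ii\log(t/t_*)R=-\ii\int_{t_*}^t\big(U_\tau^*\Nc[z(\tau)]-\tau^{-1}R\big)\,d\tau ,
$$
and let $\Lambda=6T^{9/8}$. On $|q|\leq\Lambda$ we use \eqref{eq:unw}, and the weight $\jb{q}^\alpha$ costs $O(T^{9\alpha/8})$. On $|q|>\Lambda$ we treat the two terms separately. By \eqref{Y3} and \eqref{lin4}, summed over dyadic ranges, the first is $O(\Lambda^{\alpha-1/2}T^{1/2}\delta^3)$. By \eqref{tri3} with $b=3\alpha$, the second is $O(h\Lambda^{-2\alpha}\delta^3)$. In the norm $\|\cdot\|_{\sigma'}$, the total is
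$$
O\big(h\,\ell^3T^{-3\alpha/8}(1+\delta^2)\delta^3\big)=O(h\,T^{-\alpha/4}\delta^3).
$$
Finally, $\|\Phi_sF-F+\ii sR\|_\sigma\lesssim h^2\delta^5$ for $|s|\leq h$, since $h\delta^2$ is small. This completes the proof.
\end{proof}

\section{Proofs of the Main Results}

We first transfer Proposition \ref{prop:flow} to the Gevrey norms.

\begin{lemma} \label{lem:stab}
Let $G\in\Xc$, and let $A\geq1+s_*$ bound $\|\Phi_sG\|_\Xc$ and $\|M(s,s')\|_{\Xc\to\Xc}$ for $s,s'\in[0,s_*]$. Put $\dist_s(F)=\|F-\Phi_sG\|_\Xc+|F|_\sigma$. There is $c_*>0$, independent of $G$, $A$ and $\sigma$, such that if $\dist_{s'}(F)$ and $\dist_{s'}(\tilde F)$ are at most $c_*A^{-4}$, then for all $s\in[0,s_*]$
$$
\dist_s(\Phi_{s-s'}F)\leq2A\,\dist_{s'}(F), \qquad \|\Phi_{s-s'}F-\Phi_{s-s'}\tilde F\|_\sigma\leq2A\|F-\tilde F\|_\sigma .
$$
\end{lemma}

\begin{proof}
Consider the Banach space of sequences $(F^{(n)})_{n\geq0}$ in $\Xc$ with norm $\sum\sigma^n(n!)^{-p-1}\|F^{(n)}\|_\Xc$. The map $F\mapsto(\Omega^nF)_n$ is isometric. Leibniz' formula extends $\Rc$ to a trilinear map on this space, bounded uniformly in $\sigma$. The extended equation has the solution $(\Phi_sG,0,0,\ldots)$, and $\dist_s$ is the distance to it. The linearized propagator along this solution acts by $M(s,s')$ on each component, so its norm is at most $A$. On the ball of radius $2c_*A^{-3}$, the remaining terms have Lipschitz constant $O(c_*A^{-2})$. Since $s_*A\cdot c_*A^{-2}\leq c_*$, both claims follow from Duhamel's formula and a continuity argument.
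\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Uniqueness and persistence of regularity were noted after Lemma \ref{lem:tri}. By the symmetry $z(t)\mapsto\bar z(-t)$, it suffices to consider $t\geq0$. Let $F(t)=U_t^*z(t)$.

By \eqref{hyp}, we have $\|\jb{x}^a(\Sv_0-\ev)\|_{H^8,1}\lesssim\eps$. This is an algebra norm, so the same bound holds for $z_0$. The solution then exists on $[0,1]$ with $\|z\|_{H^8,1}\lesssim\eps$. Also $\|\jb{x}^{1/2}\Nc[z]\|_{H^8,1}\lesssim\eps^3$, by \eqref{tri3} and \eqref{lin1}. Since $\alpha<\min(a,\frac12)$, estimate \eqref{lin4} gives $\|F(1)\|_{X,1}\leq\eps_1:=C\eps$.

Define $t_0=1$ and
$$
h_n=t_n^{-3\alpha/2}, \qquad t_{n+1}=e^{h_n}t_n, \qquad s_n=\log t_n, \qquad \sigma_n=t_n^{-\kappa}.
$$
Then $t_n\to\infty$, and $\sum_{k\geq n}h_kt_k^{-b}\lesssim_bt_n^{-b}$ for every $b>0$. We prove by induction that the solution exists up to time $t_n$ and that $G_n=\Phi_{-s_n}F(t_n)$ satisfies
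\be \label{eq:ind}
\|G_n\|_\Xc+\sigma_n^{-1}|G_n|_{\sigma_n}\leq2\eps_1 .
\ee
For $n=0$ the left side is at most $\eps_1$.

Assume \eqref{eq:ind} up to the index $n$. By Proposition \ref{prop:flow}, if $\eps_0$ is small, Lemma \ref{lem:stab} applies to $G_n$ with $s_*=s_{n+1}$ and
$$
A=C_1t_n^{\kappa/5}=C_1t_n^{\alpha/50} .
$$
By \eqref{eq:ind}, we have $|G_n|_{\sigma_n}\lesssim\eps A^{-5}$. The lemma gives $|\Phi_sG_n|_{\sigma_n}\lesssim\eps A^{-4}$ on $[0,s_{n+1}]$, and in particular $\|F(t_n)\|_{\sigma_n}\lesssim\eps A$. So Proposition \ref{prop:step} with $T=t_n$ extends the solution to $[t_n,t_{n+1}]$. On this interval, $\|z\|_{L^\infty}\lesssim\eps h_n^{1/2}A$ and
\be \label{eq:step}
\|F(t)-\Phi_{\log t}G_n\|_{\sigma_{n+1}}\lesssim\eps^3h_nt_n^{-\alpha/4}A^3 .
\ee
The right side is $O(\eps^3A^{-4})$. Hence we may apply Lemma \ref{lem:stab} once more, with $\sigma=\sigma_{n+1}$, from $s'=s_{n+1}$ back to $s=0$. We obtain
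\be \label{eq:incr}
\|G_{n+1}-G_n\|_{\sigma_{n+1}}\lesssim\eps^3h_nt_n^{-\alpha/4}A^4\lesssim\eps^3h_nt_n^{-\alpha/6}.
\ee
Since $\sigma^{-1}|G|_\sigma$ is nondecreasing in $\sigma$, the left side of \eqref{eq:ind} grows by at most $C\eps^3h_nt_n^{\kappa-\alpha/6}$ from $n$ to $n+1$. As $\kappa<\alpha/6$, these increments sum to $O(\eps^3)$. This closes the induction, so the solution is global.

By \eqref{eq:incr}, the sequence $G_n$ converges in $\Xc$ to some $G$, with $\|G_n-G\|_\Xc\lesssim\eps^3t_n^{-\alpha/6}$. By Proposition \ref{prop:flow}, the map $\Phi_s$ has Lipschitz constant at most $A$ on the ball of radius $2\eps_1$ for $0\leq s\leq s_{n+1}$. Together with \eqref{eq:step} and the $L^\infty$ bound, this proves \eqref{eq:scat}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix an angle and use the notation of Proposition \ref{prop:lax} for $\Phi_sG$. For $\phi\in H^1(\R_+)$, identity \eqref{eq:W} gives
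$$
WK_0\phi=\frac{1}{2\ii s}(\pt W\phi-W\pt\phi),
$$
which tends to zero in distributions as $s\to\infty$. Thus $W(s)\to0$ weakly on $(\ker K_0)^\perp$. If $K_0\phi=0$, then $\langle\phi,\tau_cu_0\rangle=0$ for all $c\geq0$. So $u_0\in(\ker K_0)^\perp$, and $u(s)\rightharpoonup0$. By \eqref{eq:scat} and dominated convergence in the angle, $e^{\ii t|\nabla|}z(t)=U_0F(t)\rightharpoonup0$ in $L^2$.

On the other hand, conservation of mass and energy keeps $\|z\|_{L^2}$ and $\|z\|_{\dot H^{1/2}}$ between two positive constants. By interpolation, $\|z\|_{\dot H^1}$ is also bounded below. So there is no strong limit in any of the three spaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Take $a=p=1$. Let $G$ be given by Proposition \ref{prop:baire} with $\|G\|_X\leq\eps$ small, and regard it as independent of the angle. For radial profiles, $|\cdot|_\sigma$ vanishes.

For $N\geq1$, let $z^N$ be the radial solution with $z^N(t_N)=U_{t_N}\Phi_{s_N}G$. We run the preceding induction downward from $G_N=G$. At each stage we use Proposition \ref{prop:step} with $T=t_n$ and $t_*=t_{n+1}$, and Lemma \ref{lem:stab} along the orbit of $G_{n+1}$. This gives \eqref{eq:step} with $G_{n+1}$ in place of $G_n$, and then \eqref{eq:incr}. Hence $z^N$ exists on $[1,t_N]$, and
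$$
\|U_t^*z^N(t)-\Phi_{\log t}G\|_X\lesssim\eps^3t^{-\alpha/10}
$$
uniformly in $N$.

The embedding $X\subset L^2$ is compact, so a subsequence of $z^N(1)$ converges in $L^2$. By the $L^2$ Lipschitz bound, the solutions converge locally uniformly in time to a solution $z$ on $[1,\infty)$. By weak lower semicontinuity, $z$ obeys the same estimate, and it is continuous in $H^8$ by Duhamel's formula. The local theory extends $z$ to $[0,1]$ with $\|z(0)\|_{H^8}\lesssim\eps$.

Now $\|z(t)\|_{\dot H^\nu}$ is a constant multiple of $\|U_t^*z(t)\|_{\dot H^\nu}$, which is unbounded by the choice of $G$. Since $z$ is bounded and $\nu\leq1$, the $\dot H^\nu$ norms of $z$ and $\Sv$ are comparable. Renaming $\eps$ completes the proof.
\end{proof}

\section{Summary and Conclusion}

Small half-wave maps on $\R^2$ with angular Gevrey regularity exist for all times, and their radiation field is governed by the resonant equation \eqref{eq:res}. The Hankel operator of the radiation field provides a Lax pair for this equation. Its conserved Hilbert--Schmidt norm limits the transfer to high frequencies, which gives global regularity. Collisions of its singular values force some transfer to occur, which makes the critical norm unbounded for suitable small data. Thus dimension two behaves differently from the higher dimensions treated so far. It remains open whether global regularity persists when only finitely many angular derivatives, or only the critical norm, are assumed to be small.

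\end{document}
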